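\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\ot}{\otimes}
\newcommand{\vt}{\overline{\otimes}}
\newcommand{\cl}{\mathcal}
\newcommand{\sub}{\subseteq}
\newcommand{\wsp}{\overline{\mathrm{span}}^{\text{w*}}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\G}{\mathbb{G}}
\newcommand{\BLT}{B(L^{2}(\G))}
\newcommand{\LO}{L^{1}(\G)}
\newcommand{\LT}{L^{2}(\G)}
\newcommand{\LI}{L^{\infty}(\G)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fcr}{\rtimes^{\cl{F}}}
\newcommand{\scr}{\overline{\rtimes}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Crossed products and amenable quantum groups]{Crossed products and the Hulanicki--Leptin theorem for locally compact quantum groups}
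\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a locally compact quantum group $\G$ is amenable if and only if its dual $\wh{\G}$ is coamenable. This solves a problem which goes back to Voiculescu. More generally, for an arbitrary action of $\G$ on a von Neumann algebra $M$ and an invariant von Neumann subalgebra $N$, there is an equivariant conditional expectation from $M$ onto $N$ if and only if $L^{2}(N)$ is equivariantly weakly contained in $L^{2}(M)$. The proof passes to the crossed products and compares the modular conjugations of dual weights. As an application, the Fubini and the spatial crossed products coincide for every action of an amenable locally compact quantum group on a dual operator space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be an action of a locally compact group $G$ on a dual operator space $X$. It has two crossed products. The spatial one, $X\scr_{\alpha}G$, is generated by copies of $X$ and of the group von Neumann algebra $L(G)$, while the Fubini one, $X\fcr_{\alpha}G$, is a space of fixed points. D. Andreou \cite{An1} showed that they agree exactly when the dual action on the latter is non-degenerate. One verifies this condition by letting an approximate identity of the Fourier algebra $A(G)$ act on the crossed product. The basic supply of approximate identities comes from the theorems of A. Hulanicki \cite{Hu} and H. Leptin \cite{Le}, according to which the following are equivalent:
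\begin{itemize}
\item[(A)] $G$ is amenable, that is, $L^{\infty}(G)$ has an invariant mean.
\item[(B)] The regular representation of $G$ has almost invariant vectors; equivalently, $C^{*}(G)=C^{*}_{r}(G)$; equivalently, $A(G)$ has a bounded approximate identity.
\end{itemize}
In fact, by results of J. Crann and M. Neufang \cite{CN} and of Andreou \cite{An2}, the two crossed products agree for all $X$ if and only if $G$ has the approximation property (AP) of U. Haagerup and J. Kraus \cite{HK}. Recently J. Crann, J. De Ro and J. Krajczok \cite{CDK} extended this characterization to the locally compact quantum groups of J. Kustermans and S. Vaes \cite{KV}.

For a quantum group $\G$, however, this does not settle the case which is classically the easiest, namely the amenable one. Conditions (A) and (B) both make sense for $\G$. The second is called coamenability of the dual $\wh{\G}$, and it easily implies the first. The problem of the converse goes back to D. Voiculescu \cite{Vo}. The converse was stated for Kac algebras by M. Enock and J.-M. Schwartz \cite{ES}, but their proof has a gap (see \cite{Ru,BT}). It was proved by Z.-J. Ruan \cite{Ru} for discrete Kac algebras, and by R. Tomatsu \cite{To}, and independently by E. Blanchard and Vaes, for all discrete quantum groups. M. Daws and V. Runde \cite{DR} identified (A) and (B) with quantum versions of Reiter's properties $(P_{1})$ and $(P_{2})$, and Crann \cite{Cr} proved that (A) implies (B) when $\G$ has the AP. Thus, to ask whether the two crossed products coincide for all amenable quantum groups is to ask whether (A) implies (B). To the best of our knowledge, this has remained open.

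In this paper we prove that \emph{every amenable locally compact quantum group has a coamenable dual} (Theorem \ref{HL}). No countability, unimodularity or regularity assumption is made. We deduce this from a theorem about arbitrary actions (Theorem \ref{mainthm}): every equivariant conditional expectation $M\to N$, normal or not, is a limit of compressions by $N$-linear partial isometries $L^{2}(N)\to L^{2}(M)$ which asymptotically intertwine the modular conjugations and the canonical representations of $\G$. In the terminology of K. De Commer and De Ro \cite{DD1,DD2}, every amenable equivariant inclusion is strongly amenable. For the trivial group this is a theorem of J. Bannon, A. Marrakchi and N. Ozawa \cite{BMO}, which builds on work of Haagerup on self-polar forms. For compact and for discrete quantum groups acting on $\sigma$-finite algebras it was proved in \cite{DD2}. The case of amenable actions of locally compact groups is due to A. Bearden and Crann \cite{BC} (see also \cite{DD1}).

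The classical proof that (A) implies (B) takes pointwise square roots of almost invariant densities. We work in the crossed products instead. Since the Fubini crossed product is functorial for maps which are not normal, an equivariant expectation induces an expectation $M\rtimes\G\to N\rtimes\G$. If it were normal and faithful, M. Takesaki's theorem on conditional expectations \cite[Theorem IX.4.2]{Tak} would show that the modular conjugations of suitable dual weights are compatible, and by the work of Vaes \cite{Va} these conjugations determine the canonical representations. We prove an asymptotic version of this compatibility. It rests on a variational formula for the modular conjugation and on a truncation lemma (Lemma \ref{trunc}), which confines the variational problem to a bounded set independent of the weight.

Section \ref{sec2} collects what we need on quantum groups, crossed products and dual weights. The two theorems above are proved in section \ref{sec3}. In section \ref{sec4} we obtain a Fej\'er theorem for Fubini crossed products by amenable quantum groups, and hence the equality of the two crossed products. Section \ref{sec5} applies this to the bimodules associated with left ideals of $\LO$.

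\section{Preliminaries and notation}\label{sec2}

Inner products are linear in the first variable. We write ucp for unital completely positive and nsf for normal semifinite faithful. We use the leg numbering notation, and $\Sigma$ denotes the flip unitary. Conditional expectations are \emph{not} assumed to be normal.

Let $X$ and $Y$ be dual operator spaces and let $L$ be a Hilbert space. Every completely bounded map $E\colon X\to Y$ has a unique amplification $\id\ot E\colon B(L)\vt X\to B(L)\vt Y$ such that
\[(\omega\ot\id)\circ(\id\ot E)=E\circ(\omega\ot\id),\qquad\omega\in B(L)_{*}.\]
It is obtained by applying $E$ to matrix entries, and it is a $B(L)$-bimodule map. It is w*-continuous, or ucp, whenever $E$ is. If a net of ucp maps $E_{i}$ converges to $E$ in the point-w* topology, then $\id\ot E_{i}\to\id\ot E$ in the same sense, as one sees by testing on product functionals.

The standard form of a von Neumann algebra $M$ is denoted by $L^{2}(M)$, and its conjugation by $J_{M}$ (see \cite[Chapter IX]{Tak}). A normal state $\theta$ is represented by a unique vector $\xi_{\theta}$ in the natural cone. We have $\|\xi_{\theta}-\xi_{\theta'}\|^{2}\leq\|\theta-\theta'\|$, and $\overline{M\xi_{\theta}}=J_{M}pJ_{M}L^{2}(M)$, where $p$ is the support of $\theta$. For an nsf weight $\nu$ we put $\mathfrak{n}_{\nu}=\{x:\nu(x^{*}x)<\infty\}$, and we write $\Lambda_{\nu}\colon\mathfrak{n}_{\nu}\to L^{2}(M)$ for its GNS map, using the uniqueness of the standard form. If $s$ is a projection in the centralizer of $\nu$, then
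\begin{equation}\label{centr}
\mathfrak{n}_{\nu}s\sub\mathfrak{n}_{\nu}\quad\text{and}\quad\Lambda_{\nu}(xs)=J_{M}sJ_{M}\Lambda_{\nu}(x),\qquad x\in\mathfrak{n}_{\nu}.
\end{equation}

Throughout, $\G$ is a \textit{locally compact quantum group}, that is, a Hopf-von Neumann algebra $(\LI,\Delta)$ with left and right invariant nsf weights. The following facts can be found in \cite{KV}. The predual $\LO$ is a Banach algebra for the product $\omega*\omega'=(\omega\ot\omega')\circ\Delta$. Let $\LT$ be the GNS space of the left invariant weight, and let $W$ be the multiplicative unitary, so that
\[W_{12}W_{13}W_{23}=W_{23}W_{12},\qquad\Delta(x)=W^{*}(1\ot x)W.\]
The slices $(\omega\ot\id)(W)$ are w*-dense in a von Neumann algebra $L(\G)=L^{\infty}(\wh{\G})$, their norm closure is a C*-algebra $C_{0}(\wh{\G})$, and $W\in\LI\vt L(\G)$. The algebras $\LI$ and $L(\G)$ together generate $\BLT$. The dual quantum group $\wh{\G}$ has comultiplication $\wh{\Delta}(a)=\Sigma W(a\ot1)W^{*}\Sigma$ and a left invariant weight $\wh{\varphi}$, whose GNS map $\wh{\Lambda}$ takes values in $\LT$. Let $J$ and $\wh{J}$ be the modular conjugations of the left invariant weights of $\G$ and $\wh{\G}$. The unitaries
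\begin{align*}
V&=(\wh{J}\ot\wh{J})\Sigma W^{*}\Sigma(\wh{J}\ot\wh{J})\in L(\G)'\vt\LI,\\
Y&=\Sigma(J\ot J)W(J\ot J)\Sigma\in L(\G)\vt\LI'
\end{align*}
satisfy
\begin{equation}\label{V}
\Delta(x)=V(x\ot1)V^{*},\qquad(\id\ot\Delta)(V)=V_{12}V_{13},
\end{equation}
and, dually, $Y(1\ot a)Y^{*}=W(a\ot1)W^{*}$ for $a\in L(\G)$. We define a normal *-homomorphism $\delta\colon\BLT\to L(\G)\vt\BLT$ by
\begin{equation}\label{delta}
\delta(T)=Y(1\ot T)Y^{*}=WV(T\ot1)V^{*}W^{*}.
\end{equation}
The two expressions agree because both give $1\ot x$ for $x\in\LI$ and $W(a\ot1)W^{*}$ for $a\in L(\G)$.

\begin{defin}
The quantum group $\G$ is \textit{amenable} if there is a state $m$ on $\LI$ such that $m((\omega\ot\id)\Delta(x))=\omega(1)m(x)$ for all $\omega\in\LO$ and $x\in\LI$. Its dual $\wh{\G}$ is \textit{coamenable} if the conditions of the next theorem hold.
\end{defin}

\begin{thm}[{\cite[Theorems 3.1 and 3.2]{BT}}]\label{BT}
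The following are equivalent, and they imply that $\G$ is amenable:
\begin{itemize}
\item[(i)] There is a state $\epsilon$ on $C_{0}(\wh{\G})$ with $\epsilon((\omega\ot\id)(W))=\omega(1)$ for all $\omega\in\LO$.
\item[(ii)] There is a net of unit vectors $\xi_{j}\in\LT$ such that $\|W(\eta\ot\xi_{j})-\eta\ot\xi_{j}\|\to0$ for all $\eta\in\LT$.
\item[(iii)] The Fourier algebra $L^{1}(\wh{\G})=L(\G)_{*}$ has a bounded approximate identity.
\item[(iv)] The canonical map from the universal C*-algebra $C_{0}^{u}(\wh{\G})$ onto $C_{0}(\wh{\G})$ is injective.
\end{itemize}
\end{thm}

The next definition is that of \cite{An1,CDK}, except that we put the quantum group in the left leg, as in \cite{Va}.

\begin{defin}
An $\LI$-\textit{comodule} $(X,\alpha)$ is a w*-closed subspace $X\sub B(H)$ with a w*-continuous complete isometry
\[\alpha\colon X\to(\LI\vt B(H))\cap(\BLT\vt X)\]
such that $(\id\ot\alpha)\circ\alpha=(\Delta\ot\id)\circ\alpha$. Its \textit{spatial} and \textit{Fubini crossed products} are
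\begin{align*}
X\scr_{\alpha}\G&=\wsp\{(a\ot1)\alpha(x):\ a\in L(\G),\ x\in X\},\\
X\fcr_{\alpha}\G&=\{y\in\BLT\vt X:\ (\id\ot\alpha)(y)=V_{12}y_{13}V_{12}^{*}\}.
\end{align*}
The \textit{dual action} $\wh{\alpha}$ is the restriction of $\delta\ot\id$ to $X\fcr_{\alpha}\G$.
\end{defin}

Since the first leg of $V$ commutes with $L(\G)$, it follows from \eqref{V} that $X\scr_{\alpha}\G\sub X\fcr_{\alpha}\G$. If $X=M$ is a von Neumann algebra and $\alpha$ is a unital *-homomorphism, we call $\alpha$ an \textit{action of $\G$ on $M$}. The spatial crossed product is then a von Neumann algebra, denoted by $M\rtimes_{\alpha}\G$.

We shall use the following results of Vaes \cite[sections 2--4]{Va}. Part (i), the quantum Digernes-Takesaki theorem, follows from Theorems 2.6 and 2.7 there. The independence statement in (iv) is Proposition 4.1, and the last identity is Theorem 4.4.

\begin{thm}\label{Vaes}
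Let $\alpha$ be an action of $\G$ on a von Neumann algebra $M$.
\begin{itemize}
\item[(i)] $M\rtimes_{\alpha}\G=M\fcr_{\alpha}\G$.
\item[(ii)] The map $T_{\alpha}=(\wh{\varphi}\ot\id)\circ\wh{\alpha}$ is an nsf operator valued weight from $M\rtimes_{\alpha}\G$ to $\alpha(M)$. For a normal weight $\nu$ on $M$, the \textit{dual weight} is $\wt{\nu}=\nu\circ\alpha^{-1}\circ T_{\alpha}$.
\item[(iii)] If $\nu$ is nsf, then so is $\wt{\nu}$, and $\sigma_{t}^{\wt{\nu}}\circ\alpha=\alpha\circ\sigma_{t}^{\nu}$. The natural representation of $M\rtimes_{\alpha}\G$ on $\LT\ot L^{2}(M)$ is a GNS representation for $\wt{\nu}$, with a GNS map satisfying
\[\Lambda_{\wt{\nu}}((a\ot1)\alpha(x))=\wh{\Lambda}(a)\ot\Lambda_{\nu}(x),\qquad a\in\mathfrak{n}_{\wh{\varphi}},\ x\in\mathfrak{n}_{\nu}.\]
\item[(iv)] The corresponding modular conjugation $\wt{J}_{M}$ on $\LT\ot L^{2}(M)$ does not depend on $\nu$. The unitary $U_{\alpha}=\wt{J}_{M}(\wh{J}\ot J_{M})$ belongs to $\LI\vt B(L^{2}(M))$ and satisfies
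\[\alpha(x)=U_{\alpha}(1\ot x)U_{\alpha}^{*},\qquad(\Delta\ot\id)(U_{\alpha})=(U_{\alpha})_{23}(U_{\alpha})_{13}.\]
\end{itemize}
\end{thm}

The unitary $U_{\alpha}$ is called the \textit{canonical implementation} of $\alpha$. It equals $1$ when $M=\mathbb{C}$. By (ii), if $\mu$ is a normal state on $M\rtimes_{\alpha}\G$ and $\theta=\mu\circ\alpha$, then
\begin{equation}\label{dual}
\wt{\theta}(y)=\wh{\varphi}\big((\id\ot\mu)\wh{\alpha}(y)\big),\qquad y\in(M\rtimes_{\alpha}\G)_{+}.
\end{equation}

\section{Equivariant conditional expectations and main results}\label{sec3}

In this section we first express the modular conjugation of a weight by a variational formula and prove a semicontinuity property of that formula. We then apply it to dual weights.

\begin{defin}
For a weight $\chi$ on a von Neumann algebra $R$, an element $b\in R$ and $t>0$, put
\begin{align*}
K_{\chi}(t,b)&=\inf\{\chi(z^{*}z)+t\chi(ww^{*}):\ z,w\in R,\ z+w=b\},\\
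I_{\chi}(b)&=\frac{1}{\pi}\int_{0}^{\infty}K_{\chi}(t,b)\,t^{-3/2}\,dt.
\end{align*}
\end{defin}

The function $K_{\chi}(\cdot,b)$ is increasing. If $Q\sub R$ is a von Neumann subalgebra, then the infimum for $\chi|_{Q}$ is taken over fewer decompositions, and so
\begin{equation}\label{mono}
I_{\chi}(b)\leq I_{\chi|_{Q}}(b),\qquad b\in Q.
\end{equation}

The next lemma is a version of the variational expression of W. Pusz and S. L. Woronowicz \cite{PW} (see also H. Kosaki \cite{Ko}). We include a proof because our weights need not be faithful.

\begin{lem}\label{var}
Let $\nu$ be an nsf weight on $R$, let $s$ be a projection in its centralizer and put $\chi=\nu(s\,\cdot\,s)$. If $\chi(b^{*}b)$ and $\chi(bb^{*})$ are finite, then
\[I_{\chi}(b)=\la J_{R}\Lambda_{\nu}(b^{*}s),\ \Lambda_{\nu}(bs)\ra.\]
\end{lem}

\begin{proof}
Put $c=sbs\in\mathfrak{n}_{\nu}\cap\mathfrak{n}_{\nu}^{*}$. We claim that $K_{\chi}(t,b)=K_{\nu}(t,c)$. If $b=z+w$, then $c=szs+sws$ and
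\[\nu((szs)^{*}(szs))\leq\chi(z^{*}z),\qquad\nu((sws)(sws)^{*})\leq\chi(ww^{*}).\]
Conversely, if $c=z+w$, then $b=z_{1}+w_{1}$ with $z_{1}=z+b(1-s)$ and $w_{1}=w+(1-s)bs$. Since $z_{1}s=zs$ and $sw_{1}=sw$, we get from \eqref{centr} that $\chi(z_{1}^{*}z_{1})\leq\nu(z^{*}z)$ and $\chi(w_{1}w_{1}^{*})\leq\nu(ww^{*})$. This proves the claim.

Let $\nabla$ be the modular operator of $\nu$. A decomposition $c=z+w$ gives a finite value in the definition of $K_{\nu}(t,c)$ exactly when $w\in\mathfrak{n}_{\nu}\cap\mathfrak{n}_{\nu}^{*}$, and in that case $\nu(ww^{*})=\|\nabla^{1/2}\Lambda_{\nu}(w)\|^{2}$. As $\Lambda_{\nu}(\mathfrak{n}_{\nu}\cap\mathfrak{n}_{\nu}^{*})$ is a core for $\nabla^{1/2}$, the spectral theorem yields
\begin{align*}
K_{\nu}(t,c)&=\inf_{\zeta\in D(\nabla^{1/2})}\big(\|\Lambda_{\nu}(c)-\zeta\|^{2}+t\|\nabla^{1/2}\zeta\|^{2}\big)\\
&=\la t\nabla(1+t\nabla)^{-1}\Lambda_{\nu}(c),\ \Lambda_{\nu}(c)\ra.
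\end{align*}
Now $\int_{0}^{\infty}t\lambda(1+t\lambda)^{-1}t^{-3/2}\,dt=\pi\lambda^{1/2}$ for $\lambda\geq0$. Therefore
\[I_{\chi}(b)=\la\nabla^{1/2}\Lambda_{\nu}(c),\ \Lambda_{\nu}(c)\ra=\la J_{R}s\Lambda_{\nu}(b^{*}s),\ s\Lambda_{\nu}(bs)\ra.\]
The projections $s$ and $J_{R}sJ_{R}$ commute. By \eqref{centr}, the first fixes $J_{R}\Lambda_{\nu}(b^{*}s)$ and the second fixes $\Lambda_{\nu}(bs)$. Hence the last inner product equals $\la J_{R}\Lambda_{\nu}(b^{*}s),\Lambda_{\nu}(bs)\ra$.
\end{proof}

The following lemma shows that, up to a small relative error, the infimum defining $K_{\chi}(t,b)$ can be taken over a bounded set which does not depend on $\chi$.

\begin{lem}\label{trunc}
Let $b=z+w$ in a unital C*-algebra and let $r>0$. Then $b=z_{1}+w_{1}$, where
\[z_{1}^{*}z_{1}\leq(1+r\|b\|)^{2}z^{*}z,\qquad w_{1}w_{1}^{*}\leq(1+r\|b\|)^{2}ww^{*}\]
and $\|z_{1}\|,\|w_{1}\|\leq\frac{1}{2r}+2\|b\|$.
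\end{lem}

\begin{proof}
Put $c=(1+r^{2}z^{*}z)^{-1}$, $d=(1+r^{2}ww^{*})^{-1}$, $z_{0}=zc$ and $w_{0}=dw$. Then $\|z_{0}\|,\|w_{0}\|\leq\frac{1}{2r}$, and
\[1-c=r^{2}z_{0}^{*}z,\qquad1-d=r^{2}ww_{0}^{*}.\]
Since $ww^{*}z+wz^{*}z=wb^{*}z$, we have
\[z_{0}+w_{0}=d\big((1+r^{2}ww^{*})z+w(1+r^{2}z^{*}z)\big)c=dbc+r^{2}w_{0}b^{*}z_{0}.\]
Also $b=dbc+db(1-c)+(1-d)b$. Thus $b=z_{1}+w_{1}$, where
\[z_{1}=(1-r^{2}w_{0}b^{*})z_{0}+db(1-c),\qquad w_{1}=w_{0}+(1-d)b.\]
Clearly $\|w_{1}\|\leq\frac{1}{2r}+\|b\|$, and so $\|z_{1}\|\leq\frac{1}{2r}+2\|b\|$. Finally, $z_{1}=kz$ and $w_{1}=wl$, where
\begin{align*}
k&=(1-r^{2}w_{0}b^{*})(1+r^{2}zz^{*})^{-1}+r^{2}dbz_{0}^{*},\\
l&=(1+r^{2}w^{*}w)^{-1}+r^{2}w_{0}^{*}b.
\end{align*}
Both $k$ and $l$ have norm at most $1+r\|b\|$, which gives the two operator inequalities.
\end{proof}

\begin{pro}\label{lsc}
Let $R$ and $Q\sub B(H)$ be von Neumann algebras, and let $F_{i}\colon R\to B(H)$ be a net of normal ucp maps such that
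\begin{equation}\label{into}
\|f\circ F_{i}\|\to0\quad\text{for every }f\in B(H)_{*}\text{ which vanishes on }Q.
\end{equation}
Let $\chi$ be a normal weight on $B(H)$. If $b\in R$, $b_{0}\in Q$ and $F_{i}(b)\to b_{0}$ in the w*-topology, then
\[I_{\chi|_{Q}}(b_{0})\leq\liminf_{i}I_{\chi\circ F_{i}}(b).\]
\end{pro}

\begin{proof}
We first show that, for each $t>0$,
\begin{equation}\label{lscK}
K_{\chi|_{Q}}(t,b_{0})\leq\liminf_{i}K_{\chi\circ F_{i}}(t,b).
\end{equation}
Let $C$ be a number larger than the right hand side and let $r>0$. After passing to a subnet, we obtain from Lemma \ref{trunc} \emph{bounded} nets $(z_{i})$ and $(w_{i})$ in $R$ with $z_{i}+w_{i}=b$ and
\[\chi\big(F_{i}(z_{i}^{*}z_{i}+tw_{i}w_{i}^{*})\big)\leq(1+r\|b\|)^{2}C.\]
Along a further subnet, $F_{i}(z_{i})$, $F_{i}(w_{i})$, $F_{i}(z_{i}^{*}z_{i})$ and $F_{i}(w_{i}w_{i}^{*})$ converge in the w*-topology, say to $z$, $w$, $x$ and $y$. Then $z+w=b_{0}$. By \eqref{into} and boundedness, $z$ and $w$ are annihilated by every normal functional which vanishes on $Q$. So $z,w\in Q$.

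By complete positivity, the matrix
\[\begin{pmatrix}1&z\\z^{*}&x\end{pmatrix}=\lim_{i}\begin{pmatrix}1&F_{i}(z_{i})\\F_{i}(z_{i})^{*}&F_{i}(z_{i}^{*}z_{i})\end{pmatrix}\]
is positive. Hence $z^{*}z\leq x$, and similarly $ww^{*}\leq y$. A normal weight is w*-lower semicontinuous, so
\[K_{\chi|_{Q}}(t,b_{0})\leq\chi(z^{*}z)+t\chi(ww^{*})\leq\chi(x+ty)\leq(1+r\|b\|)^{2}C.\]
Letting $r\to0$, we obtain \eqref{lscK}.

Now take $0<t_{0}<\dots<t_{n}$. Since the functions $K_{\chi\circ F_{i}}(\cdot,b)$ are increasing, \eqref{lscK} gives
\[\liminf_{i}I_{\chi\circ F_{i}}(b)\geq\frac{1}{\pi}\sum_{k=1}^{n}K_{\chi|_{Q}}(t_{k-1},b_{0})\int_{t_{k-1}}^{t_{k}}t^{-3/2}\,dt.\]
The supremum of these lower sums is $I_{\chi|_{Q}}(b_{0})$, because $K_{\chi|_{Q}}(\cdot,b_{0})$ is increasing too.
\end{proof}

We turn to dual weights. For an action $\alpha$ of $\G$ on $M$, consider the selfadjoint subspace
\[\cl{B}_{M}=\mathrm{span}\{\alpha(y)(a\ot1)\alpha(x):\ x,y\in M,\ a\in\mathfrak{n}_{\wh{\varphi}}\cap\mathfrak{n}_{\wh{\varphi}}^{*}\}\sub M\rtimes_{\alpha}\G.\]

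\begin{lem}\label{forms}
Let $\theta$ be a normal state on $M$, not necessarily faithful. There is a linear map $\Gamma_{\theta}\colon\cl{B}_{M}\to\LT\ot L^{2}(M)$ such that
\begin{equation}\label{Gamma}
\Gamma_{\theta}\big(\alpha(y)(a\ot1)\alpha(x)\big)=\alpha(y)\big(\wh{\Lambda}(a)\ot x\xi_{\theta}\big).
\end{equation}
For $x\in M$ and $b\in\cl{B}_{M}$ we have
\[I_{\theta}(x)=\la J_{M}x^{*}\xi_{\theta},\ x\xi_{\theta}\ra,\qquad I_{\wt{\theta}}(b)=\la\wt{J}_{M}\Gamma_{\theta}(b^{*}),\ \Gamma_{\theta}(b)\ra.\]
\end{lem}

\begin{proof}
Let $p$ be the support of $\theta$. Add to $\theta$ a normal semifinite weight with support $1-p$ to obtain an nsf weight $\nu$. Then $p$ is in the centralizer of $\nu$ and $\theta=\nu(p\,\cdot\,p)$. The vector $\Lambda_{\nu}(p)=pJ_{M}\Lambda_{\nu}(p)$ lies in the natural cone and represents $\theta$, so $\Lambda_{\nu}(xp)=x\xi_{\theta}$ for $x\in M$. The formula for $I_{\theta}$ now follows from Lemma \ref{var}.

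By Theorem \ref{Vaes}(iii), the projection $s=\alpha(p)$ is in the centralizer of $\wt{\nu}$. Since $T_{\alpha}$ is an $\alpha(M)$-bimodule map, $\wt{\theta}=\wt{\nu}(s\,\cdot\,s)$. By Theorem \ref{Vaes}(iii) again, $\cl{B}_{M}s\sub\mathfrak{n}_{\wt{\nu}}$, and the map $\Gamma_{\theta}(b):=\Lambda_{\wt{\nu}}(bs)$ satisfies \eqref{Gamma}. The formula for $I_{\wt{\theta}}$ follows from Lemma \ref{var} and Theorem \ref{Vaes}(iv).
\end{proof}

\begin{defin}
Let $\alpha$ be an action of $\G$ on $M$. A unital von Neumann subalgebra $N\sub M$ is \textit{invariant} if $\alpha(N)\sub\LI\vt N$. In that case $\beta=\alpha|_{N}$ is an action on $N$, and a conditional expectation $E\colon M\to N$ is called \textit{equivariant} if $(\id\ot E)\circ\alpha=\beta\circ E$. For $N=\mathbb{C}1$ we speak of an \textit{invariant state}.
\end{defin}

\begin{thm}\label{mainthm}
Let $\alpha$ be an action of a locally compact quantum group $\G$ on a von Neumann algebra $M$, let $N\sub M$ be an invariant von Neumann subalgebra and put $\beta=\alpha|_{N}$. For a conditional expectation $E\colon M\to N$ the following are equivalent:
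\begin{itemize}
\item[(i)] $E$ is equivariant.
\item[(ii)] There is a net of left $N$-linear partial isometries $u_{j}\colon L^{2}(N)\to L^{2}(M)$ such that $u_{j}^{*}xu_{j}\to E(x)$ in the w*-topology for every $x\in M$, and
\[J_{M}u_{j}-u_{j}J_{N}\to0,\qquad U_{\alpha}(1\ot u_{j})-(1\ot u_{j})U_{\beta}\to0\]
in the strong operator topology.
\item[(iii)] $E$ extends to a ucp map $\Psi\colon B(L^{2}(M))\to B(L^{2}(N))$ such that
\[(\id\ot\Psi)(U_{\alpha})=U_{\beta},\qquad\Psi(J_{M}TJ_{M})=J_{N}\Psi(T)J_{N},\quad T\in B(L^{2}(M)).\]
\end{itemize}
\end{thm}

\begin{proof}
(i)$\implies$(ii): Write $\wt{M}=M\rtimes_{\alpha}\G$, $\wt{N}=N\rtimes_{\beta}\G$ and $H=\LT\ot L^{2}(N)$. We regard $\wt{N}\sub\BLT\vt N$ both as a subalgebra of $\wt{M}$ and as a subalgebra of $B(H)$. In the first three steps we fix a normal state $\rho$ on $N$, together with a normal state $\mu$ on $B(H)$ such that $\mu\circ\beta=\rho$.

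\medskip\noindent\textit{Step 1: normal approximations of $E$.}
Let $F$ be the restriction of $\id\ot E$ to $\wt{M}$. It fixes $\wt{N}$ pointwise and $F\circ\alpha=\beta\circ E$. For $y\in\wt{M}$, apply $\id\ot\id\ot E$ to the identity $(\id\ot\alpha)(y)=V_{12}y_{13}V_{12}^{*}$. Using equivariance on the left and the bimodule property on the right, we get
\[(\id\ot\beta)(F(y))=V_{12}F(y)_{13}V_{12}^{*}.\]
Thus $F(\wt{M})\sub N\fcr_{\beta}\G=\wt{N}$, by Theorem \ref{Vaes}(i).

There is a net of normal ucp maps $E_{i}\colon M\to B(L^{2}(N))$ which converges to $E$ in the point-w* topology. Indeed, if $e$ is a finite rank projection on $L^{2}(N)$, then $eE(\cdot)e$ is a pointwise limit of normal ucp maps into $B(eL^{2}(N))$ (see \cite[section 1.6]{BO}). One adds a normal state times $1-e$ to these maps and lets $e$ increase to $1$. Put
\[F_{i}=(\id\ot E_{i})|_{\wt{M}}\colon\wt{M}\to B(H),\qquad\theta_{i}=\mu\circ F_{i}\circ\alpha,\qquad\rho_{i}=\theta_{i}|_{N}.\]
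Then $F_{i}\to F$ in the point-w* topology, and the normal states $\theta_{i}$ converge pointwise to $\mu\circ\beta\circ E=\rho\circ E$. Consequently, the following nets converge weakly to $0$:
\begin{itemize}
\item[(a)] $f\circ F_{i}$ in $\wt{M}_{*}$, for every $f\in B(H)_{*}$ vanishing on $\wt{N}$;
\item[(b)] $g\circ F_{i}\circ\alpha$ in $M_{*}$, for every $g\in B(H)_{*}$ vanishing on $\beta(N)$;
\item[(c)] $\rho_{i}-\rho$ in $N_{*}$.
\end{itemize}
All of them depend affinely on $E_{i}$, so Day's convexity argument applies. Namely, we use Mazur's theorem in finite direct sums of these preduals and replace $(E_{i})$ by a net of convex combinations of its tails. We may therefore assume that (a), (b) and (c) converge to $0$ \emph{in norm}, while still $E_{i}\to E$. In particular, $\xi_{\rho_{i}}\to\xi_{\rho}$.

\medskip\noindent\textit{Step 2: the dual weights factor through one fixed weight.}
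Define a normal weight $\chi$ on $B(H)$ by
\[\chi(y)=\wh{\varphi}\big((\id\ot\mu)(\delta\ot\id)(y)\big),\qquad y\in B(H)_{+}.\]
The normal maps $(\delta\ot\id)\circ(\id\ot E_{i})$ and $(\id\ot\id\ot E_{i})\circ(\delta\ot\id)$ are equal, since they agree on elementary tensors. Hence
\[\chi(F_{i}(y))=\wh{\varphi}\big((\id\ot(\mu\circ F_{i}))\wh{\alpha}(y)\big),\qquad y\in\wt{M}_{+}.\]
Apply \eqref{dual} to the state $\mu\circ F_{i}$ on $\wt{M}$, to its restriction to $\wt{N}$, and to $\mu|_{\wt{N}}$. This gives
\begin{equation}\label{factor}
\chi\circ F_{i}=\wt{\theta_{i}},\qquad\wt{\theta_{i}}|_{\wt{N}}=\wt{\rho_{i}},\qquad\chi|_{\wt{N}}=\wt{\rho}.
\end{equation}

\medskip\noindent\textit{Step 3: convergence of the conjugations.}
Let $b\in\cl{B}_{N}\sub\cl{B}_{M}$. By \eqref{Gamma} we have $\Gamma_{\rho_{i}}(b)\to\Gamma_{\rho}(b)$ in norm, and likewise for $b^{*}$. So $I_{\wt{\rho_{i}}}(b)\to I_{\wt{\rho}}(b)$, by Lemma \ref{forms}. By (a), Proposition \ref{lsc} applies with $R=\wt{M}$, $Q=\wt{N}$ and $b_{0}=b$. Together with \eqref{factor} and \eqref{mono}, it yields
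\[I_{\wt{\rho}}(b)\leq\liminf_{i}I_{\wt{\theta_{i}}}(b)\leq\limsup_{i}I_{\wt{\theta_{i}}}(b)\leq\lim_{i}I_{\wt{\rho_{i}}}(b)=I_{\wt{\rho}}(b).\]
Thus $I_{\wt{\theta_{i}}}(b)\to I_{\wt{\rho}}(b)$. By Lemma \ref{forms} and polarization,
\begin{equation}\label{polar}
\la\wt{J}_{M}\Gamma_{\theta_{i}}(b^{*}),\ \Gamma_{\theta_{i}}(c)\ra\to\la\wt{J}_{N}\Gamma_{\rho}(b^{*}),\ \Gamma_{\rho}(c)\ra,\qquad b,c\in\cl{B}_{N}.
\end{equation}

Let $u_{i}\colon L^{2}(N)\to L^{2}(M)$ be the $N$-linear partial isometry which sends $x\xi_{\rho_{i}}$ to $x\xi_{\theta_{i}}$ for $x\in N$ and vanishes on $(N\xi_{\rho_{i}})^{\perp}$. Put $v_{i}=1\ot u_{i}$. Then $v_{i}$ intertwines the two representations of $\BLT\vt N$, so \eqref{Gamma} shows that $v_{i}\Gamma_{\rho_{i}}(b)=\Gamma_{\theta_{i}}(b)$ for $b\in\cl{B}_{N}$. Hence $\|v_{i}\Gamma_{\rho}(b)-\Gamma_{\theta_{i}}(b)\|\to0$. The closure of $\Gamma_{\rho}(\cl{B}_{N})$ contains $\LT\ot\overline{N\xi_{\rho}}$, and the $v_{i}$ are contractions. So \eqref{polar} implies
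\begin{equation}\label{c1}
\la\wt{J}_{M}v_{i}\Xi,\ v_{i}\Xi'\ra\to\la\wt{J}_{N}\Xi,\ \Xi'\ra,\qquad\Xi,\Xi'\in\LT\ot\overline{N\xi_{\rho}}.
\end{equation}

We repeat the argument for the states themselves. By (b), Proposition \ref{lsc} applies to the maps $F_{i}\circ\alpha\colon M\to B(H)$, the algebra $Q=\beta(N)$ and the weight $\mu$. For $x\in N$ it gives $I_{\rho}(x)\leq\liminf_{i}I_{\theta_{i}}(x)$. On the other hand, $I_{\theta_{i}}(x)\leq I_{\rho_{i}}(x)\to I_{\rho}(x)$. Since $\|u_{i}x\xi_{\rho}-x\xi_{\theta_{i}}\|\to0$, Lemma \ref{forms} and polarization give
\begin{equation}\label{c2}
\la J_{M}u_{i}\zeta,\ u_{i}\zeta'\ra\to\la J_{N}\zeta,\ \zeta'\ra,\qquad\zeta,\zeta'\in\overline{N\xi_{\rho}}.
\end{equation}
Finally, for $x\in M$ and $y_{1},y_{2}\in N$ we have $\theta_{i}(y_{2}^{*}xy_{1})\to\rho(y_{2}^{*}E(x)y_{1})$. Hence
\begin{equation}\label{c3}
\la xu_{i}\zeta,\ u_{i}\zeta'\ra\to\la E(x)\zeta,\ \zeta'\ra,\qquad x\in M,\ \zeta,\zeta'\in\overline{N\xi_{\rho}}.
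\end{equation}

\medskip\noindent\textit{Step 4: conclusion.}
Any finitely many vectors $\zeta_{k}\in L^{2}(N)$ lie in $\overline{N\xi_{\rho}}$ for a suitable $\rho$: it suffices that the support of $\rho$ fix all the vectors $J_{N}\zeta_{k}$. Index a new net by a positive error together with finite subsets of $\LT$, $L^{2}(N)$ and $M$. We obtain $N$-linear partial isometries $u_{j}$ for which \eqref{c2} and \eqref{c3} hold on all of $L^{2}(N)$, and \eqref{c1} holds for all elementary tensors, hence on all of $H$. In particular $u_{j}^{*}xu_{j}\to E(x)$. For $\Xi\in H$, \eqref{c1} with $\Xi'=\wt{J}_{N}\Xi$ gives
\[\|\wt{J}_{M}v_{j}\Xi-v_{j}\wt{J}_{N}\Xi\|^{2}\leq2\|\Xi\|^{2}-2\,\mathrm{Re}\la\wt{J}_{M}v_{j}\Xi,\ v_{j}\wt{J}_{N}\Xi\ra\to0.\]
In the same way, $J_{M}u_{j}-u_{j}J_{N}\to0$ strongly. Therefore
\[U_{\alpha}v_{j}-v_{j}U_{\beta}=\wt{J}_{M}\big(\wh{J}\ot(J_{M}u_{j}-u_{j}J_{N})\big)+(\wt{J}_{M}v_{j}-v_{j}\wt{J}_{N})(\wh{J}\ot J_{N})\]
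tends strongly to $0$, and (ii) is proved.

\medskip\noindent
(ii)$\implies$(iii): Passing to a subnet, we may assume that the maps $T\mapsto u_{j}^{*}Tu_{j}$ converge in the point-w* topology to a completely positive map $\Psi$. It extends $E$, so it is unital and $u_{j}^{*}u_{j}\to1$. The two identities in (iii) follow from the two limits in (ii).

\medskip\noindent
(iii)$\implies$(i): The ucp map $\id\ot\Psi$ sends the unitary $U_{\alpha}$ to a unitary. So $U_{\alpha}$ is in its multiplicative domain, and for $x\in M$ we get
\[(\id\ot E)(\alpha(x))=(\id\ot\Psi)(U_{\alpha}(1\ot x)U_{\alpha}^{*})=U_{\beta}(1\ot E(x))U_{\beta}^{*}=\beta(E(x)).\qedhere\]
\end{proof}

\begin{cor}\label{weakcont}
With $M$, $N$, $\alpha$ and $\beta$ as above, the following are equivalent:
\begin{itemize}
\item[(i)] There is an equivariant conditional expectation from $M$ onto $N$.
\item[(ii)] $L^{2}(N)$ is equivariantly weakly contained in $L^{2}(M)$, in the sense that
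\[x\mapsto x,\qquad J_{M}xJ_{M}\mapsto J_{N}xJ_{N},\qquad(\omega\ot\id)(U_{\alpha})\mapsto(\omega\ot\id)(U_{\beta}),\]
for $x\in N$ and $\omega\in\LO$, defines a *-homomorphism from the C*-algebra generated by these operators on $L^{2}(M)$ into $B(L^{2}(N))$.
\end{itemize}
\end{cor}

\begin{proof}
(i)$\implies$(ii): Let $\Psi$ be as in Theorem \ref{mainthm}(iii). It has the required values, and $N$ and $J_{M}NJ_{M}$ lie in its multiplicative domain. For $T\in B(L^{2}(M))$ we have $(\id\ot\Psi)(U_{\alpha}(1\ot T))=U_{\beta}(1\ot\Psi(T))$, and similarly with the factors reversed. Slicing these identities, we see that each $(\omega\ot\id)(U_{\alpha})$ is in the multiplicative domain as well.

(ii)$\implies$(i): By Arveson's theorem, the *-homomorphism extends to a ucp map $\Psi\colon B(L^{2}(M))\to B(L^{2}(N))$. Since $M$ commutes with $J_{M}NJ_{M}$, its image commutes with $J_{N}NJ_{N}=N'$. Thus $E=\Psi|_{M}$ is a conditional expectation onto $N$. Moreover $(\id\ot\Psi)(U_{\alpha})=U_{\beta}$, which is all that was used to prove (iii)$\implies$(i) in Theorem \ref{mainthm}.
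\end{proof}

\begin{cor}\label{states}
An action $\alpha$ of $\G$ on a von Neumann algebra $M$ has an invariant state if and only if there is a net of unit vectors $\xi_{j}\in L^{2}(M)$ such that
\[\|U_{\alpha}(\eta\ot\xi_{j})-\eta\ot\xi_{j}\|\to0,\qquad\eta\in\LT.\]
\end{cor}

\begin{proof}
Given an invariant state, apply Theorem \ref{mainthm} with $N=\mathbb{C}1$ and put $\xi_{j}=u_{j}(1)$. These are eventually unit vectors, since $u_{j}^{*}u_{j}\to1$. Conversely, given such a net, any w*-cluster point of the corresponding vector states on $M$ is invariant, because $U_{\alpha}$ implements $\alpha$.
\end{proof}

\begin{thm}\label{HL}
A locally compact quantum group $\G$ is amenable if and only if $\wh{\G}$ is coamenable. Thus amenability is equivalent to each of the conditions of Theorem \ref{BT}.
\end{thm}

\begin{proof}
One direction is part of Theorem \ref{BT}. Suppose that $\G$ is amenable. This means that the action $\Delta$ of $\G$ on $\LI$ has an invariant state. Put $U=U_{\Delta}$ and let $\xi_{j}\in\LT$ be as in Corollary \ref{states}. It remains to pass from $U$ to the regular representation, which we do by Fell's absorption argument.

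By Theorem \ref{Vaes}(iv) and \eqref{V},
\begin{align*}
U_{23}V_{13}U_{23}^{*}&=(\id\ot\Delta)(V)=V_{12}V_{13},\\
V_{12}U_{13}V_{12}^{*}&=(\Delta\ot\id)(U)=U_{23}U_{13}.
\end{align*}
Hence $V_{13}U_{23}^{*}V_{13}^{*}=U_{23}^{*}V_{12}=U_{13}V_{12}U_{13}^{*}$. With $Z=U^{*}V$, this reads
\[Z_{13}^{*}V_{12}Z_{13}=U_{23}^{*}.\]
Fix a unit vector $\zeta\in\LT$, put $\Theta_{j}=Z(\zeta\ot\xi_{j})$, and let $\epsilon_{0}$ be a w*-cluster point of the states $T\mapsto\la(T\ot1)\Theta_{j},\Theta_{j}\ra$ on $\BLT$. For $\omega\in\BLT_{*}$ we have
\[\la((\id\ot\omega)(V)\ot1)\Theta_{j},\ \Theta_{j}\ra=\la(\omega\ot\id)(U^{*})\xi_{j},\ \xi_{j}\ra\to\omega(1).\]
Therefore $\epsilon_{0}((\id\ot\omega)(V))=\omega(1)$. Consider the *-antiautomorphism $\kappa(T)=\wh{J}T^{*}\wh{J}$ of $\BLT$. By the definition of $V$,
\[\kappa((\omega\ot\id)(W))=(\id\ot(\omega\circ\kappa))(V).\]
So the restriction of $\epsilon_{0}\circ\kappa$ to $C_{0}(\wh{\G})$ is a state satisfying condition (i) of Theorem \ref{BT}.
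\end{proof}

\begin{remark}
Two other special cases deserve mention. Applied to the inclusion $\beta(N)\sub\LI\vt N$, with the action $\Delta\ot\id$, Corollary \ref{weakcont} says that amenability and strong amenability of actions, in the sense of \cite{DD1}, coincide. Applied to the adjoint action $a\mapsto W^{*}(1\ot a)W$ on $L(\G)$, Corollary \ref{states} says that inner amenability and strong inner amenability (see \cite{Cr,DD2}) coincide. Both statements hold for every locally compact quantum group.
\end{remark}

\section{An application to crossed products of dual operator spaces}\label{sec4}

For an $\LI$-comodule $(X,\alpha)$, the Fourier algebra acts on the Fubini crossed product by
\[\omega\cdot y=(\omega\ot\id)(\wh{\alpha}(y)),\qquad\omega\in L(\G)_{*},\ y\in X\fcr_{\alpha}\G.\]
By Theorem \ref{HL}, an amenable quantum group has the AP, so the equality of the two crossed products can now be read off from \cite{CDK}. We give a direct argument on the lines of \cite[section 4]{An1} and \cite{CN}, which also provides a summation method by states.

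\begin{lem}\label{smooth}
Let $\G$ be any locally compact quantum group and let $(X,\alpha)$ be an $\LI$-comodule. Then $\omega\cdot y\in X\scr_{\alpha}\G$ for all $\omega\in L(\G)_{*}$ and $y\in X\fcr_{\alpha}\G$.
\end{lem}

\begin{proof}
Put $S=X\scr_{\alpha}\G$. This is a w*-closed left module over $L(\G)\ot1$. Since $W\in\BLT\vt L(\G)$ and multiplication is separately w*-continuous, $\BLT\vt S$ is invariant under left multiplication by $W_{12}$. For $x\in X$, the comodule identity gives
\[\alpha(x)_{23}W_{12}=W_{12}(\id\ot\alpha)(\alpha(x))\in\BLT\vt S.\]
Slicing the first leg, we get $\alpha(x)(a\ot1)\in S$ for $a$ in a w*-dense subspace of $L(\G)$. So $S$ is also a right module, and $\BLT\vt S$ is invariant under right multiplication by $W_{12}^{*}$. If $y\in X\fcr_{\alpha}\G$, then \eqref{delta} shows that
\[\wh{\alpha}(y)=W_{12}V_{12}y_{13}V_{12}^{*}W_{12}^{*}=W_{12}(\id\ot\alpha)(y)W_{12}^{*}\in\BLT\vt S,\]
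and the lemma follows by slicing once more.
\end{proof}

\begin{thm}\label{fejer}
For a locally compact quantum group $\G$ the following are equivalent:
\begin{itemize}
\item[(i)] $\G$ is amenable.
\item[(ii)] There is a net of normal states $\omega_{j}$ on $L(\G)$ such that $\omega_{j}\cdot y\to y$ in the w*-topology, for every $\LI$-comodule $(X,\alpha)$ and every $y\in X\fcr_{\alpha}\G$.
\end{itemize}
In this case, $X\fcr_{\alpha}\G=X\scr_{\alpha}\G$ for every $\LI$-comodule $(X,\alpha)$.
\end{thm}

\begin{proof}
(i)$\implies$(ii): By Theorem \ref{HL} there are unit vectors $\xi_{j}$ as in Theorem \ref{BT}(ii). Let $\omega_{j}$ be the vector state of $J\xi_{j}$. The definition of $Y$ shows that $\|Y^{*}(J\xi_{j}\ot\eta)-J\xi_{j}\ot\eta\|\to0$ for all $\eta\in\LT$. Hence, if $X\sub B(H)$ and $\Xi,\Xi'\in\LT\ot H$, then by \eqref{delta}
\[\la(\omega_{j}\cdot y)\Xi,\ \Xi'\ra=\la y_{23}Y_{12}^{*}(J\xi_{j}\ot\Xi),\ Y_{12}^{*}(J\xi_{j}\ot\Xi')\ra\to\la y\Xi,\ \Xi'\ra.\]
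Since $\|\omega_{j}\cdot y\|\leq\|y\|$, this proves (ii).

(ii)$\implies$(i): For $X=\mathbb{C}$, condition (ii) says that $(\omega_{j}\ot\id)(\delta(a))\to a$ for all $a\in L(\G)$. The pentagon identity gives $(\id\ot\delta)(W)=W_{12}W_{13}$, and therefore $((\id\ot\omega_{j})(W)\ot1)W\to W$. So $(\id\ot\omega_{j})(W)\to1$ in the w*-topology, and any w*-cluster point of $(\omega_{j})$ satisfies condition (i) of Theorem \ref{BT}. Thus $\G$ is amenable.

The last assertion follows from (ii) and Lemma \ref{smooth}.
\end{proof}

\section{Bimodules and ideals of $\LO$}\label{sec5}

Let $\cl{J}$ be a closed left ideal of $\LO$, with annihilator $\cl{J}^{\perp}\sub\LI$. Following M. Anoussis, A. Katavolos and I. Todorov \cite{AKT}, who considered groups, we put $\Theta(h)(T)=(\id\ot h)(V(T\ot1)V^{*})$ for $h\in\LO$ and $T\in\BLT$, and
\begin{align*}
(\mathrm{Ran}\,\cl{J})^{\perp}&=\{T\in\BLT:\ \Theta(h)(T)=0\text{ for all }h\in\cl{J}\},\\
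\mathrm{Bim}(\cl{J}^{\perp})&=\wsp\{axa':\ a,a'\in L(\G),\ x\in\cl{J}^{\perp}\}.
\end{align*}
For groups, these spaces were identified with crossed products in \cite[section 5]{An1}. The same identification gives the next corollary.

\begin{cor}
If $\G$ is amenable, then $\mathrm{Bim}(\cl{J}^{\perp})=(\mathrm{Ran}\,\cl{J})^{\perp}$ for every closed left ideal $\cl{J}$ of $\LO$.
\end{cor}

\begin{proof}
For $x\in\cl{J}^{\perp}$, $h\in\cl{J}$ and $\omega\in\LO$ we have $(\omega\ot h)(\Delta(x))=(\omega*h)(x)=0$. Thus $(\cl{J}^{\perp},\Delta)$ is an $\LI$-comodule and $\Theta(h)(x)=0$. Each $\Theta(h)$ is a normal $L(\G)$-bimodule map, so $\mathrm{Bim}(\cl{J}^{\perp})\sub(\mathrm{Ran}\,\cl{J})^{\perp}$.

For the other inclusion, consider the normal injective *-homomorphism $\Phi(T)=V(T\ot1)V^{*}$. If $T\in(\mathrm{Ran}\,\cl{J})^{\perp}$, then $\Phi(T)\in\BLT\vt\cl{J}^{\perp}$, and \eqref{V} gives $(\id\ot\Delta)(\Phi(T))=V_{12}\Phi(T)_{13}V_{12}^{*}$. By Theorem \ref{fejer},
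\[\Phi(T)\in\cl{J}^{\perp}\fcr_{\Delta}\G=\cl{J}^{\perp}\scr_{\Delta}\G.\]
Since $(a\ot1)\Delta(x)=\Phi(ax)$ for $a\in L(\G)$ and $x\in\cl{J}^{\perp}$, the last space is contained in $\Phi(\mathrm{Bim}(\cl{J}^{\perp}))$. Hence $T\in\mathrm{Bim}(\cl{J}^{\perp})$.
\end{proof}

\end{document}
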